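\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}\newcommand{\D}{\mathbf D}
\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}
\newcommand{\Hf}{H^1_{\mathrm f}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
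\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Reciprocity laws at the cusp and Selmer groups of twisted Rankin convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We represent modular forms, of any slope at $p$, by \'etale classes with coefficients in distributions on a disc, and prove an explicit reciprocity law for their cup products. We deduce cases of the Bloch--Kato conjecture in analytic rank zero for the Rankin convolution of two newforms twisted by a third eigenform, in the unbalanced range. The case of an Eisenstein series contains the finiteness theorem of Kings, Loeffler and Zerbes. The third form may also be cuspidal. We make no ordinarity assumption and no assumption on residual representations.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}

The Bloch--Kato conjecture predicts that a Selmer group is finite whenever the corresponding $L$-value is non-zero. Let $f,g$ be cuspidal newforms of weights $k>l\ge1$. Let $M(f),M(g)$ be their $p$-adic Galois representations, and put $M(f\otimes g)=M(f)\otimes M(g)$. Kings, Loeffler and Zerbes \cite[\S11.7]{KLZ} proved that, for integers $l\le s\le k-1$,
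\begin{equation}\label{eq:klz}
L(f\times g,s)\ne0\quad\Longrightarrow\quad \Hf(\Q,M(f\otimes g)(s))=0 .
\end{equation}
They assume that $p\ge5$ is prime to the levels, that both forms are ordinary, non-Eisenstein and $p$-distinguished, and that the Galois image is large.

Two such critical values, exchanged by the functional equation, multiply to give the central value of $L(f\times g\times h)$ for an Eisenstein series $h$ of weight $m\le k-l$. So \eqref{eq:klz} is a statement about twists of $M(f\otimes g)$ by \emph{reducible} modular representations. The purpose of this paper is to prove it for irreducible twists as well. A cuspidal $h$ leaves no cyclotomic variable, so the Euler system argument of \cite{KLZ} is unavailable. The argument which replaces it also dispenses with ordinarity and with the large image hypothesis.

\subsection{Statements of the main results}

Call a newform \emph{regular at $p$} if either its weight is at least $2$, or its weight is $1$ and its Galois representation restricted to $G_{\Q_p}$ is a sum of two distinct characters. All $L$-functions below are the primitive ones.

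\begin{lettertheorem}\label{thm:A}
Let $p$ be any prime. Let $f,g$ be cuspidal newforms of weights $k>l$, with $g$ regular at $p$.
\begin{enumerate}
\item[(a)] \textup{(Cuspidal twists.)} Let $h$ be a cuspidal newform of weight $m\le k-l$, regular at $p$, with $\varepsilon_f\varepsilon_g\varepsilon_h=1$. Suppose that
\begin{enumerate}
\item[(i)] $M(f\otimes g\otimes h)$ is absolutely irreducible;
\item[(ii)] the local root numbers of $f\times g\times h$ are $+1$ at all finite places;
\item[(iii)] $g$ and $h$ are not both supercuspidal at $p$.
\end{enumerate}
Then, for $s=(k+l+m-2)/2$,
\[L(f\times g\times h,s)\ne0\quad\Longrightarrow\quad \Hf(\Q,M(f\otimes g\otimes h)(s))=0 .\]
\item[(b)] \textup{(Eisenstein twists.)} If $l\le s\le k-1$ and $L(f\times g,s)\neq0$, then $\Hf(\Q,-)$ vanishes for $M(f\otimes g)(s)$ and for its Tate dual.
\end{enumerate}
\end{lettertheorem}

Conditions (ii) and (iii) hold if the levels of $g$ and $h$ are coprime \cite{Pr}. In that case, for weights at least $2$, part (a) applies at \emph{every} prime, including $2$, $3$, the non-ordinary and residually reducible primes, and the primes dividing the levels. Taking $h$ dihedral gives a version of \eqref{eq:klz} over real and imaginary quadratic fields.

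The main input is the following reciprocity law, stated precisely as Theorem \ref{thm:erl}.

\begin{lettertheorem}\label{thm:B}
Let $\kappa_1,\kappa_2$ be distribution-valued classes representing modular forms $G_1,G_2$, and supported on well-separated discs. Then the dual exponential of $\kappa_1\cup\kappa_2$ is a non-zero period times the Rankin--Cohen bracket $[G_1,G_2]$.
\end{lettertheorem}

\begin{lettercorollary}\label{cor:C}
Let $E/\Q$ be an elliptic curve, and $\rho$ an odd irreducible two-dimensional Artin representation with splitting field $F$, such that $L(E,\rho,1)\ne0$. Then the $\rho$-part of $\mathrm{Sel}_{p^\infty}(E/F)$ is finite for every $p$ at which $\rho$ is locally a sum of two distinct characters.
\end{lettercorollary}

\begin{lettercorollary}\label{cor:D}
Let $f,g$ have coprime levels and weights $k\ge2l\ge4$. Suppose that $f$ has trivial character, and that $g$ is neither of CM type nor supercuspidal at $p$. If $L(f\times g\times g^*,\frac k2+l-1)\ne0$, then $\Hf(\Q,M(f)(\frac k2)\otimes\ad^0M(g))=0$.
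\end{lettercorollary}

\begin{remark}
Theorem \ref{thm:A} should hold without (i)--(iii) and without regularity in weight one, but we have not been able to prove this. We also obtain no bound for the orders of the finite Selmer groups, and no converse.
\end{remark}

\subsection{Outline of the proofs}

Theorem \ref{thm:B} is proved directly at the critical weight, with no analytic continuation. We restrict both classes to a small disc around the cusp $\infty$. There each class is determined by a $q$-expansion, and the cup product is an explicit double integral. This follows Kato's method \cite{Ka}, in the form given to it by Colmez and Wang \cite{Wa,CW}. The classes attached to forms of infinite slope come from Pan's description of completed cohomology \cite{Pan}.

When the $L$-value is non-zero we thus obtain a global class $\kappa$ which is not finite at $p$. We show that $\kappa$ lifts along the first-order deformations of $M(f)$ provided by Taylor--Wiles primes. Hence $\kappa$ is orthogonal to the dual Selmer group under a tame height pairing attached to each such prime. Changing the Frobenius element of the prime by a commutator changes this pairing, and it follows that the dual Selmer group is zero.

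\subsubsection*{Comparison with earlier work}
Loeffler and Zerbes \cite{LZ} extended \eqref{eq:klz} to forms of finite slope. See \cite{BuS} for recent work with one CM form, and \cite{HR} for Euler system arguments without large image.

For three cusp forms, Darmon--Rotger \cite{DR2} and Bertolini--Seveso--Venerucci \cite{BSV} proved reciprocity laws for diagonal classes in Hida families. Our pairing of distributions is of the kind used in \cite{BSV}, and our classes of auxiliary level imitate the twisted cycles of \cite{DR2}. Marannino \cite{Ma} allows supercuspidal forms in the balanced range. Unbalanced Selmer groups were bounded in \cite{ACR,CD}, under ordinarity and image hypotheses, when one or two of the forms have CM.

The limits over auxiliary primes follow the ultrapatching method of \cite{NT,ACHTW}. Admissible cochains and a Heisenberg commutator are used, for ring class characters, in \cite{OAI}.

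\section{Setup and notation}

\subsection{Modular curves}

Fix a finite extension $L\subset\overline\Q_p$ of $\Q_p$, with integers $\cO$; we enlarge it when necessary. Tensor products are over $L$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$. We put $\B_n=\B^+_{\mathrm{dR}}/t^n$, and $\D(V)=\varinjlim_F(V\otimes\B_{\mathrm{dR}})^{G_F}$, the limit being over finite extensions $F/L$.

For neat $K\subset\GL_2(\widehat\Z)$, let $Y_K/\Q$ be the modular curve. The limit of these curves classifies elliptic curves up to isogeny with a basis $(e_1,e_2)$ of the adelic Tate module. A continuous representation of $K_p$ defines a sheaf on $Y_K$, and we write $\mathscr H$ for the standard one, so that $\det\mathscr H=L(1)$. For $v=x_1e_1+x_2e_2$ put $z=x_2/x_1$. Let $P\subset\GL_2$ be the subgroup preserving $x_1$. It acts on $z$ by affine maps, and $N\subset P$ denotes the translations.

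Modular forms of weight $w$ are sections of $\Omega^1(\log)\otimes\omega^{w-2}$, where $\omega$ is the target of the Hodge--Tate map on $\mathscr H$. We put $\theta=q\,d/dq$. A newform $g$ on $Y_1(N_g)$ generates a representation $\pi_g=\pi_g^p\otimes\pi_{g,p}$ of $\GL_2(\A_f)$, whose isotypic part in \'etale cohomology carries a Tate twist of $M(g)$. We write $g^*$ for the conjugate form. Let $\mathcal S_g$ be the kernel of the map from $\pi_{g,p}$ to its $N$-coinvariants. It is irreducible under $P(\Q_p)$.

We put $H_K=H^1(Y_{K,\overline\Q},\Sym^{k-2}\mathscr H(1))$. Its $\pi_{f^*}$-isotypic summand $H_f$ is a sum of copies of $M(f)^*$.

\subsection{Distributions on discs}

A \emph{disc} $B$ is a closed disc in the $z$-line with centre in $\Q_p$ and radius in $p^\Z$. We write $B^+$ for the concentric disc whose radius is $p$ times as large. For $w\in\Z$, let $\cD_w(B)$ be the Banach dual of the space of functions $x_1^{w-2}\phi(z)$ with $\phi$ analytic on $B$. It is a continuous representation of any small enough $K_p$. For $w\geq2$ it has $\Sym^{w-2}\mathscr H$ as a quotient.

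\begin{lemma}\label{lem:sum}
Let $u\ne1$ be a sufficiently small translation. Then $\|\mu\|_{B^+}\le C\|(u-1)\mu\|_B$ for all $\mu\in\cD_w(B)$. If $\mu$ vanishes on $\phi=1$, then $\mu\in(u-1)\cD_w(B^+)$. If $\zeta\ne1$ is a root of unity, then $\zeta u-1$ is invertible.
\end{lemma}

\begin{proof}
On functions, $u-1$ is $d/dz$ times an invertible operator. So there is a bounded operator $\Sigma$, from functions on $B^+$ to functions on $B$, with $(u-1)\Sigma\phi=\phi$ and with $\Sigma(u-1)\phi-\phi$ constant. Dualising gives the first two claims. The last holds because $\|u-1\|<|p|\le|\zeta-1|$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $S$ be a finite set containing $p$ and the primes at which $K$ or a Galois representation $V$ is ramified. After replacing $B$ by $B^+$, a Galois-invariant class in $V\otimes H^1(Y_{K,\overline\Q},\cD_w(B))$ comes from a unique class on $Y_{K,\Z[1/S]}$.
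\end{lemma}

\begin{proof}
The geometric monodromy contains a small translation, so it has no invariants. Let $c$ be a geometric cocycle representing the class. For $\sigma$ in the arithmetic fundamental group there is a unique $\mu_\sigma$ with $\sigma c-c=d\mu_\sigma$. Then $\sigma\mapsto\mu_\sigma$ is a cocycle extending $c$, and it is continuous in $\cD_w(B^+)$ by Lemma \ref{lem:sum}.
\end{proof}

\subsection{Expansions at the cusp}\label{sec:cusp}

Let $M$ be divisible by the level of $K$ and by a large power of $p$, and let $F\supset L(\mu_M)$ be finite over $L$. The Tate curve, with $e_1=(q^{1/r})_r$ and $e_2=(\zeta_r)_r$, is a point of $Y_K$ over $F\langle q^{1/M}/p\rangle[1/q]$. We call this the \emph{cusp disc}. Adjoining $\overline F$ and all roots of $q$ gives a perfectoid cover with group $\cP=\overline{\langle u\rangle}\rtimes G_F$. Its de Rham period ring modulo $t^n$ is
\[\mathbb B_n=\widehat{\bigoplus}_{i\in\Q_{\ge0}}\B_n\,\tilde q^{\,i},\]
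where $\tilde q^{\,i}$ is the Teichm\"uller lift. The group $G_F$ fixes $\tilde q^{\,i}$ and multiplies $z$ by $\chi$. The element $u$ sends $z$ to $z+M$ and $\tilde q^{\,i}$ to $\zeta e^{Mit}\tilde q^{\,i}$, where $\zeta$ is a root of unity which is trivial exactly when $Mi\in\Z$.

By Abhyankar's lemma and almost purity, restriction to the cusp disc gives maps
\[H^j(Y_K,W)\to H^j(\cP,W\widehat\otimes\mathbb B_n)\]
for our coefficient sheaves $W$. They respect cup products, and have analogues over $\overline F$. For $Mi\in\Z$ there is a $\cP$-equivariant map
\[\lambda_i:\cD_w(B)\widehat\otimes\mathbb B_n\to\B_n,\qquad \textstyle\sum_j\mu_j\tilde q^{\,j}\mapsto\mu_i(e^{-itz}).\]

\begin{definition}
Let $V$ be de Rham at $p$, and $\kappa\in H^1(Y_K,V\otimes\cD_w(B))$. Letting $n\to\infty$, we put
\[a_i(\kappa)=\frac{\lambda_i(\kappa(u))}{Mt}\in\Fil^{-1}\D(V),\qquad \kappa(q)=\sum_{Mi\in\Z_{\geq0}} a_i(\kappa)q^i.\]
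\end{definition}

This does not depend on $M$, $F$ or the radius of the cusp disc. The groups $N(\A_f)$ and $\{\beta_d:z\mapsto dz\}_{d\in\Q_{>0}}$ move the Tate point by substitutions in $q$. So, exactly as for modular forms,
\begin{equation}\label{eq:borel}
a_i(n(b)\kappa)=\psi(ib)\,a_i(\kappa),\qquad a_i(\beta_d\kappa)=d^{-1}a_{di}(\kappa),
\end{equation}
for a standard character $\psi$ of $\A_f/\widehat\Z$.

Modulo $t^{k-1}$, the function $e^{-itz}$ is a polynomial of degree at most $k-2$. The same formula therefore defines $G_F$-equivariant maps
\[\alpha_i:H_K\to\B_{k-1}.\]
Modulo $t$, the series $\sum\alpha_iq^i$ is by construction the restriction to the cusp disc of Faltings' Hodge--Tate map \cite{Fa}. That map identifies $\Fil^0\D(H_K)$ Hecke-equivariantly with the modular forms of weight $k$ and level $K$. Thus on $\Fil^0\D(H_K)$ the map $\alpha_i$ is the $i$-th Fourier coefficient.

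\begin{lemma}\label{lem:explicit}
Let $x$ be the centre of $B$. With coefficients in $\cD_w(B^+)$, the $\tilde q^{\,i}$-component of $\kappa$ is a coboundary if $Mi\notin\Z$. If $Mi\in\Z$, it is cohomologous to
\[\sigma\mapsto a_i(\kappa)\int_x^{\sigma x}\tilde q^{\,i}e^{itz}\,\delta_z\,t\,dz,\]
where $\delta_z$ is evaluation at $e_1+ze_2$.
\end{lemma}

\begin{proof}
The integrand is a $\cP$-equivariant one-form, so the formula defines a cocycle, and its invariant $a_i$ is $a_i(\kappa)$. After subtracting it we may assume $a_i(\kappa)=0$. Multiplication by $e^{-itz}$ turns the action of $u$ on the $\tilde q^{\,i}$-component into $\zeta$ times translation. In either case Lemma \ref{lem:sum} lets us subtract a coboundary so that the cocycle vanishes at $u$. Its values are then $u$-invariant, hence zero.
\end{proof}

\section{Classes attached to modular forms}

\subsection{Definition}

\begin{definition}\label{def:rep}
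Let $G$ be a modular form of weight $r\ge1$, and $w\in\{r,2-r\}$. Let $V$ be de Rham with Hodge--Tate weights in $\{1,2-w\}$, and $0\ne\eta\in\D(V)$. A class $\kappa\in H^1(Y_{K,\Z[1/S]},V\otimes\cD_w(B))$ \emph{represents $G$ with period $\eta$} if, for all $\gamma\in\GL_2(\A^p_f)$,
\[\theta^{(r-w)/2}(\gamma\kappa)(q)=|\det\gamma|^{a}\,\eta\cdot(\gamma G)(q),\]
where the integer $a$ depends only on $w$.
\end{definition}

The set of forms represented with a given $(V,w,\eta)$, on varying discs, is closed under linear combinations and under $\GL_2(\A_f^p)$. By \eqref{eq:borel} it is also stable under $\beta\in P(\Q_p)$, which replaces $B$ by $\beta B$. We may twist both $\kappa$ and $G$ by a finite order character of the determinant.

All the classes constructed below are eigenvectors for the Hecke operators outside $S$. When $G\in\pi_g$, the representation $V$ is a Tate twist of $M(g)^*$.

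\subsection{Cusp forms}

A \emph{Jacquet vector} in $\pi_{h,p}$ is a non-zero vector fixed by $N(\Z_p)$ which is an eigenvector for $P(\Z_p)$, and for $U_p=\sum_{a\bmod p}(z\mapsto a+pz)$ with non-zero eigenvalue.

\begin{proposition}\label{prop:stevens}
Let $h$ have weight $m\ge2$, and suppose $\pi_{h,p}$ is not supercuspidal. There is a Jacquet vector $v_p$ such that all forms in $\pi_h^p\otimes v_p$ are represented, with $w=m$ and a common period.
\end{proposition}

\begin{proof}
After twisting, there is a $v_p$ fixed by $P(\Z_p)$ whose $U_p$-eigenvalue has valuation at most $(m-1)/2$. Let $B$ be the unit disc. On cochains valued in the kernel of $\cD_m(B)\to\Sym^{m-2}\mathscr H$, the operator $U_p$ has norm at most $|p|^{m-1}$. So, as in Stevens' control theorem, the classical eigenclasses lift uniquely to $\cD_m(B)$. With Lemma \ref{lem:descent}, this gives classes $\kappa_v$ depending equivariantly on $v\in\pi_h^p$.

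By \eqref{eq:borel} and the uniqueness of Whittaker functionals, all the $a_1(\kappa_v)$ are multiples of one vector $\eta$. By \eqref{eq:borel} and the invariance under $P(\Z_p)$, the same is true of $a_i(\kappa_v)$ when $i>0$ is a $p$-adic unit, while $a_i(\kappa_v)=0$ when $i$ is not $p$-integral. The $U_p$-relation then gives it for all $i>0$. If $a_0(\kappa_v)$ were non-zero, \eqref{eq:borel} would give $h$ the Hecke eigenvalues of an Eisenstein series at almost all primes $\equiv1\bmod M$, which is impossible.

So $\kappa_v(q)$ is $\eta$ times a scalar series. Reducing modulo $t$ and applying Faltings' theorem shows that $\eta\ne0$, and that the series is a fixed non-zero multiple of $(v\otimes v_p)(q)$.
\end{proof}

Let $E_l$ be the space of locally analytic vectors, in the completed $H^1$ of the modular curves with $\mathbf C_p$-coefficients, on which the Lie algebra of the Borel subgroup containing $P$ acts by the character $(0,l)$. Let $M^\dagger_w$ be the space of overconvergent forms of weight $w$. We ignore twists by algebraic characters. We also localise at the Hecke eigensystem of $g$, which removes all contributions from $H^0$.

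\begin{theorem}[{Pan \cite[Theorems 1.0.1, 1.0.2 and \S5]{Pan}}]\label{thm:pan}
For $l\ge1$ there is a surjection $E_l\to M^\dagger_{2-l}$, equivariant for $\GL_2(\A_f^p)$ and the Borel subgroup at $p$. If $l\ge2$ it has an equivariant section.
\end{theorem}

The surjection is constructed in \emph{op.cit.} as an edge map in $\operatorname{Lie}N$-cohomology. One descends a class along a compact open subgroup of $N(\Q_p)$, restricts to the fibre of the Hodge--Tate period map at $\infty$, and evaluates the resulting cocycle. On the cusp disc this is the construction of \S\ref{sec:cusp} modulo $t$.

\begin{proposition}\label{prop:pan}
Let $g$ have weight $l\ge1$ and be regular at $p$. Then all forms in $\pi_g^p\otimes\mathcal S_g$ are represented, with $w=2-l$ and a common period. If $l=1$, the same holds for $\pi_g^p\otimes v_p$, for some Jacquet vector $v_p$.
\end{proposition}

\begin{proof}
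We first find an eigenform $G\in M^\dagger_{2-l}$, new away from $p$, which lifts to a vector of $E_l$ with the same level and the same eigenvalues for all Hecke operators.

If $l\ge2$, take $G=\theta^{1-l}g^{[p]}$, where $g^{[p]}$ is the $p$-depletion. This is overconvergent, because $U_p$ kills $g^{[p]}$ and is invertible on $M^\dagger_l/\theta^{l-1}M^\dagger_{2-l}$ at each level $\Gamma_1(N)$ \cite{Co}. The lift is given by the section in Theorem \ref{thm:pan}.

If $l=1$, twist $g$ so that it has an ordinary $p$-stabilisation $G$. Let $R$ be the local ring at $G$ of the weight one fibre of Hida's Hecke algebra. Applying the ordinary projector to Theorem \ref{thm:pan} gives a surjection of $R$-modules onto the generalised eigenspace of $G$, which is the linear dual of $R$. The eigencurve is smooth at $G$ \cite[Theorem 1.1]{BD}, so $R$ is Gorenstein and its dual is free. Hence the surjection splits over $R$, which gives the lift.

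Expand the lift in a Banach basis of $\mathbf C_p$ over $L$. Some coordinate is an $L$-rational eigenvector with non-zero image in $M^\dagger_{2-l}$. By the Eichler--Shimura relation, its Galois span is a sum of copies of a Tate twist $V^*$ of $M(g)$. Choose a copy with non-zero image. That image lies in the line spanned by $G$, by the $q$-expansion principle.

The orbit map of a vector in $E_l$ is, up to a power of $\det$, an analytic function of $\gamma e_2$ which is homogeneous of degree $-l$. By the Hochschild--Serre sequence, $V^*$ therefore maps to the cohomology of some $Y_{K,\overline\Q}$ with coefficients in such functions on a neighbourhood of $z=\infty$. The transform $\delta_v\mapsto(v'\mapsto(v\wedge v')^{-l})$ sends $\delta_0^{(j)}/j!$ to $\pm\binom{-l}{j}z^{-l-j}$, and these binomial coefficients have valuation $O(\log j)$. Its inverse thus maps our functions into $\cD_{2-l}(B)$ for a large disc $B$, and takes evaluation at $e_2$ to evaluation on $\phi=1$.

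Absorb the power of $\det$ into $V$. The action of the centre then shows that $V$ has Hodge--Tate weights $1$ and $l$. So $\Fil^0\D(V)=0$, and the expansion of the class given by Lemma \ref{lem:descent} is determined modulo $t$. Hence this class represents $\theta^{l-1}G$. Translates under $\GL_2(\A_f^p)\times P(\Q_p)$ give the remaining forms.
\end{proof}

\subsection{Eisenstein series}

Fix a prime $c\nmid6p$. Let $\Phi=\bigotimes\Phi_v$ be a Schwartz function on $\A_f^2$ which transforms by a character under $\widehat\Z^\times$. Assume that $\int\Phi_c=0$, and that $\Phi_p$ is supported on $\{x_1\ne0,\ z\in B\}$. For $m\ge1$, let $E^m_\Phi$ be the holomorphic Eisenstein series $\sum_{(a,b)\in\Q^2}\Phi(a,b)(a\tau+b)^{-m}$, suitably scaled. Its non-constant part is
\[\sum_{a,n\in\Q_{>0}}n^{m-1}\bigl(\Phi^\flat(a,n)+(-1)^m\Phi^\flat(-a,-n)\bigr)q^{an},\]
where $\Phi^\flat$ is the Fourier transform in the second variable \cite[\S3]{Ka}.

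\begin{proposition}\label{prop:eis}
The form $E^m_\Phi$ is represented, with $w=2-m$ and $V=L(1)$. At a prime $\ell\equiv1\bmod M$ outside $S$, the Hecke eigenvalue of the class is $2$ modulo $\ell-1$.
\end{proposition}

\begin{proof}
After rescaling, $\Phi_c$ defines a degree zero divisor supported on the $c$-power torsion of the universal elliptic curve. We may assume it is integral, and then a multiple of it is the divisor of a norm-compatible theta function. The construction of Eisenstein--Iwasawa classes \cite[\S4.1]{KLZ}, applied to this function, gives a class with values in $L(1)$-valued measures on the support of $\Phi_p$. Its integral against a locally constant $\phi$ is the Kummer class of the Siegel unit $g_{\phi\Phi}$. Let $\kappa$ be its image in $\cD_{2-m}(B)(1)$.

The construction is equivariant away from $p$. So the Hecke eigenvalue is read off from the relation $\sum 1_{\Lambda'}=1_\Lambda+\ell\cdot1_{\ell\Lambda}$, where $\Lambda'$ runs over the sublattices of index $\ell$ in $\Lambda=\Z_\ell^2$.

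The expansion of $\kappa$ is determined modulo $t$, so it is obtained by integrating $x_1^{-m}$. For locally constant $\phi(x_1)$ the same procedure gives $\theta\log g_{\phi\Phi}$, whose non-constant part is
\[-\sum_{a,n>0}a\bigl(\phi(a)\Phi^\flat(a,n)+\phi(-a)\Phi^\flat(-a,-n)\bigr)q^{an}.\]
Both sides are continuous in $\phi$. Letting $\phi\to x_1^{-m}$ and applying $\theta^{m-1}$ gives the non-constant part of $-E^m_\Phi$. For $m\ge2$ both constant terms vanish, since $\Phi(0,b)=0$. For $m=1$ they agree by the Kummer congruences, which apply because $\int\Phi_c=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

\subsection{The cup product}\label{sec:cup}

Let $G_1,G_2$ have weights $l,m$, with $k-l-m$ even and non-negative. Let $\kappa_j$ represent $G_j$, with data $(V_j,w_j,\eta_j,B_j)$, and suppose $B_1^+\cap B_2^+=\varnothing$. Put
\[\nu=\tfrac12(k-w_1-w_2),\qquad b_1=\nu+w_1-1,\qquad b_2=\nu+w_2-1.\]
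These three integers lie in $[0,k-2]$, and $b_1+b_2=k-2$. The rule
\[\delta_v\otimes\delta_{v'}\mapsto v^{b_1}v'^{\,b_2}(v\wedge v')^{-1-\nu}\]
defines a continuous equivariant pairing $\cD_{w_1}(B_1^+)\times\cD_{w_2}(B_2^+)\to\Sym^{k-2}\mathscr H(-1-\nu)$. Since $Y_K$ is affine, the Hochschild--Serre sequence gives a class
\[\xi=\kappa_1\cup\kappa_2\in H^1(\Z[1/S],U\otimes H_K),\qquad U=V_1\otimes V_2(-2-\nu).\]

The Hodge--Tate weights of $U$ are among $-\nu,-b_1,-b_2,\nu+2-k$, so they lie in $[2-k,0]$. Hence
\[\Fil^0\D(U\otimes H_K)=\D(U)\otimes\Fil^0\D(H_K),\]
and cup product with $\log\chi$ identifies $\D(U)$ with $\varinjlim_F H^1(F,U\otimes\B_{k-1})$. By Kato's description of the dual exponential as division by $\log\chi$, we have
\begin{equation}\label{eq:alphaexp}
\alpha_i(x)=\alpha_i(\exp^*x)\cup\log\chi\qquad\text{for }x\in H^1(\Q_p,U\otimes H_K).
\end{equation}
Let $\eta=\eta_1\otimes\eta_2\in\D(U)$. We normalise the Rankin--Cohen bracket of weight $k$ as
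\[[G_1,G_2]=\sum_{r+s=(k-l-m)/2}\frac{(-1)^r\,\theta^rG_1\cdot\theta^sG_2}{r!\,s!\,(r+l-1)!\,(s+m-1)!}.\]

\subsection{Proof of the theorem}

\begin{theorem}[Theorem \ref{thm:B}]\label{thm:erl}
We have $\exp^*\xi=C\,\eta\otimes[G_1,G_2]$, where $C\in\Q^\times$ depends only on $k,w_1,w_2$.
\end{theorem}

\begin{proof}
We compute $\lambda_n(\kappa_1\cup\kappa_2)\in H^2(\cP,U\otimes\B_{k-1}(1))$, for $n\in\frac1M\Z$. It is a convergent sum of cup products of the components of index $i$ and $i'$, with $i+i'=n$. This cohomology group is finite-dimensional, so the coboundaries are closed. By Lemma \ref{lem:explicit}, only $i,i'\in\frac1M\Z$ contribute, and the contribution of $(i,i')$ is $a_i(\kappa_1)a_{i'}(\kappa_2)t^2$ times
\[(\sigma,\tau)\mapsto\int_{z=x}^{\sigma x}\int_{z'=\sigma x'}^{\sigma\tau x'}\frac{e^{t(iz+i'z')}\,\bigl\langle v^{b_1}v'^{\,b_2},e^{-ntZ}\bigr\rangle}{(z'-z)^{1+\nu}}\,dz\,dz'.\]
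Here $x,x'$ are the centres of the discs, $v=e_1+ze_2$ and $v'=e_1+z'e_2$. We regard $\Sym^{k-2}\mathscr H$ as the dual of the polynomials of degree at most $k-2$ in a variable $Z$.

The numerator is translation-invariant, so it has the form $\sum_{j\le k-2}C_jt^j(z'-z)^j$. Write $y^{\underline a}=y(y-1)\cdots(y-a+1)$. At $z=0$ we have $\langle v^{b_1}v'^{\,b_2},Z^a\rangle=z'^{\,a}\,b_2^{\underline a}/(k-2)^{\underline a}$. Therefore
\[C_j=\sum_{a=0}^j\frac{i'^{\,j-a}(-i-i')^a}{(j-a)!\,a!}\,\frac{b_2^{\underline a}}{(k-2)^{\underline a}}
=\frac1{(k-2)^{\underline j}}\sum_{r+s=j}\frac{(-1)^r\,b_2^{\underline r}\,b_1^{\underline s}}{r!\,s!}\,i^ri'^{\,s},\]
by the Chu--Vandermonde identity.

Let $\overline{\cP}$ be the image of $\cP$ in $P(\Z_p)$. The double integral of $(z'-z)^{j-\nu-1}$ is a cocycle on $\overline\cP$ with values in $\Q_p(1+j-\nu)$. We have $H^2(\overline\cP,\Q_p(1+j-\nu))=H^1(\chi(G_F),\Q_p(j-\nu))$, which is zero unless $j=\nu$. For $j=\nu$, the associated Lie algebra cocycle takes the value $(x'-x)/(x'-x)=1$ on $(\partial_z,z\partial_z)$. By Lazard's isomorphism its class is $\pm\log\chi$.

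Using \eqref{eq:alphaexp} and the formula for $C_\nu$, we obtain
\[(\exp^*\xi)(q)=\pm\frac{b_1!\,b_2!}{(k-2)^{\underline\nu}}\sum_{r+s=\nu}\frac{(-1)^r\,\theta^r\kappa_1(q)\otimes\theta^s\kappa_2(q)}{r!\,s!\,(r+w_1-1)!\,(s+w_2-1)!},\]
where terms involving a negative factorial are omitted. If $w_1=2-l$ we replace $r$ by $r+l-1$, and similarly for $w_2$. The right-hand side becomes $C\eta\,[G_1,G_2](q)$.

The same calculation applies to the translates by any $\gamma\in\GL_2(\A_f^p)$, up to a fixed power of $|\det\gamma|$. Taking $\gamma$ scalar shows that this power is trivial, unless both sides vanish. These translates reach every geometric component, so the $q$-expansion principle completes the proof.
\end{proof}

\section{Non-vanishing}

\subsection{Test vectors}

In case (b) of Theorem \ref{thm:A} we assume for now that $m:=2s+2-k-l$ is at least $1$.

\begin{proposition}\label{prop:nonzero}
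Under the hypotheses of either part of Theorem \ref{thm:A}, including the non-vanishing of the $L$-value, we can choose $\kappa_1,\kappa_2$ as in \S\ref{sec:cup} so that the projection $\xi_f$ of $\xi$ to $U\otimes H_f$ has $\exp^*\xi_f\neq0$. Here $G_1\in\pi_g$ and $G_2\in\pi_h$ in case \textup{(a)}, after possibly exchanging $g$ and $h$. In case \textup{(b)}, $G_1\in\pi_g$ and $G_2=E^m_\Phi$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:erl}, we need the bracket to have non-zero projection to $\pi_{f^*}$.

(a) By the theorem of Harris and Kudla (see \cite{HK} and \cite[Theorem 4.2]{DR1}), condition (ii) and the non-vanishing of the central value imply that the bracket induces a non-zero map $\pi_g\otimes\pi_h\to\pi_{f^*}$. By \cite{Pr} this map is a product of local trilinear forms. Let $\mathcal T$ be the factor at $p$. Exchanging $g$ and $h$ if necessary, we may assume that $\pi_{h,p}$ is not supercuspidal, and that it is a principal series if $\pi_{g,p}$ is one. Let $v_p$ be the Jacquet vector of Proposition \ref{prop:stevens} or \ref{prop:pan}.

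By second adjointness, $v_p$ is the image of $1_{\Z_p}$ under a surjection onto $\pi_{h,p}$ from a principal series, realised on $\mathbf P^1(\Q_p)$. On that principal series,
\[\mathcal T(v_0,v_1,\phi)=\int_{\mathbf P^1}\phi(z)\,\mathcal T_z(v_0,v_1),\]
where $\mathcal T_z(v_0,v_1)$ is locally constant in $z$, and $\mathcal T_\infty$ is a non-zero Borel-equivariant pairing.

We claim that $\mathcal T_\infty(v_0,v_1)\ne0$ for some $v_0$ and some $v_1\in\mathcal S_g$. If not, $\mathcal T_\infty$ factors through the two Jacquet modules. In the unitary normalisation, the characters occurring in the Jacquet module of a tempered representation have absolute value $\delta^e$. Here $\delta$ is the modulus character, and $e=\frac12$ for principal series, $e=1$ for special representations. Equivariance would give $e_f+e_g=e_h$. Then $\pi_{h,p}$ would be special and $\pi_{g,p}$ a principal series, which we have excluded.

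Choose vectors away from $p$ on which the trilinear form is non-zero. Let $\kappa_1$ represent the resulting form in $\pi_g$ with component $v_1$ at $p$. Choose $b\notin B_1^+$ so large that $\mathcal T_b(v_0,v_1)\ne0$. Let $\kappa_2$ be the translate, by $z\mapsto b+p^az$, of the class with component $v_p$. For large $a$ the discs are separated as required, and $\mathcal T(v_0,v_1,1_{b+p^a\Z_p})\ne0$.

(b) By the Rankin--Selberg method, the pairing of the bracket with a vector of $\pi_{f^*}$ is a non-zero multiple of the partial $L$-value times the local zeta integrals at $S$. These integrals converge, since the representations are tempered and $m\ge1$, and none vanishes identically.

At $p$, for $\Phi_p$ supported away from $0$, the zeta integral has the form above, with
\[\mathcal T_\infty(v_0,v_1)=\int v_0(y)v_1(-y)|y|^{m/2-1}d^\times y\]
in Kirillov models. This is non-zero for some $v_1\in\mathcal S_g$. We take $\Phi_p$ supported over a small disc around a large $b$, as before.

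Finally, choose $c$ so that the unitary local components of $\pi_{f^*}$ and $\pi_g$ at $c$ are not isomorphic. The zeta integral at $c$ then cannot factor through $\Phi_c\mapsto\int\Phi_c$. So it is non-zero for some $\Phi_c$ of integral zero.
\end{proof}

From now on we fix these classes, and put $V=U\otimes M(f)^*$. Comparing weights shows that $V^*(1)$ is $M(f\otimes g\otimes h)(s)$ in case (a), and $M(f\otimes g)(s)$ in case (b). In both cases $V^*(1)$ is pure of weight at most $-1$.

\section{Taylor--Wiles primes and norm relations}

\subsection{Frobenius elements}

Let $G_S=G_{\Q,S}$, where $S$ contains the primes dividing $M$. Let $\Omega$ be the field cut out by $M(f)$, $M(g)$, $M(h)$ and $\mu_{Mp^\infty}$. In case (b) we let $M(h)$ denote the trivial representation of dimension two.

The Lie algebra of $\mathrm{Gal}(\Omega/\Q)$ is reductive. It therefore has no cohomology in a semisimple module without invariants. If $W$ is such a module, then
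\begin{equation}\label{eq:res}
H^1(\Q,W)\to\mathrm{Hom}(G_\Omega,W)\ \text{ is injective.}
\end{equation}

\begin{lemma}\label{lem:sigma}
There is a $\sigma\in G_S$ fixing $\mu_{Mp^\infty}$ and $p^{1/p^\infty}$, whose eigenvalues $\alpha^{\pm1},\beta^{\pm1},\gamma^{\pm1}$ on $M(f),M(g),M(h)$ satisfy $\alpha^2\ne1$ and $\alpha\beta^{\pm1}\gamma^{\pm1}\ne1$.
\end{lemma}

We call such an element \emph{good}.

\begin{proof}
The Zariski closure of $\mathrm{Gal}(\Omega/\Q)$ contains the Hodge--Tate cocharacter, by Sen's theorem, and the weight cocharacter, by purity. A combination of the two is killed by $\chi$, and has weights $\pm(k-1)$, $\pm(l-1)$ and $\pm(m-1)$ on the three representations. (In case (b) the last pair is zero.) Hodge--Tate characters of $\mathrm{Gal}(\Q(\mu_{p^\infty})/\Q)$ are powers of $\chi$ up to finite order. So this cocharacter lies in the identity component of the closure of $G_{\Q(\mu_{Mp^\infty})}$.

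Since $k\geq l+m$, the required inequalities define a non-empty open subset of that component. Choose $\sigma$ in this subset and close to $1$, so that its powers also satisfy the inequalities. By \eqref{eq:res}, the Kummer class of $p$ has open image on $G_\Omega$. So some power of $\sigma$, multiplied by an element of $G_\Omega$, fixes $p^{1/p^\infty}$.
\end{proof}

\subsection{The norm relation}

Let $\ell\notin S$ be a prime with $\ell\equiv1\bmod Mp^n$. Let $K_0\subset K$ be the subgroup fixing the line through $e_2$ modulo $\ell$. The ratio of the diagonal entries gives a surjection from $K_0$ to a cyclic group $\langle d\rangle$ of order $p^n$, and we let $K_1$ be its kernel. Let $\Tr_0,\Tr_\infty$ be the pushforwards along the two degeneracy maps $Y_{K_0}\to Y_K$.

For $a\in\mathbf P^1(\mathbf F_\ell)$, let $\kappa_{j,a}$ be the translate of $\kappa_j$ to the corresponding neighbour of the base vertex of the Bruhat--Tits tree. The class $\kappa_{1,0}\cup\kappa_{2,1}$ is defined at the level of matrices which are scalar modulo $\ell$. We let $\zeta_\ell$ be its trace to level $K_1$. Its denominator is bounded independently of $\ell$.

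Let $A_1,A_2$ be the Hecke eigenvalues of $\kappa_1,\kappa_2$ at $\ell$, and let $T$ be the Hecke operator on $H_K$.

\begin{proposition}\label{prop:norm}
Let $\zeta$ be the trace of $\zeta_\ell$ to level $K_0$. Then $\Tr_0\zeta=Q_0\xi$ and $\Tr_\infty\zeta=Q_\infty\xi$, for polynomials $Q_0,Q_\infty\in\cO[T]$ satisfying
\[Q_0\equiv0,\qquad Q_\infty\equiv4+A_1A_2T-A_1^2-A_2^2-T^2\pmod{\ell-1}.\]
\end{proposition}

\begin{proof}
The centre and the normalising factors act by powers of $\ell$, which we suppress. The affine group acts simply transitively on pairs of distinct elements of $\mathbf F_\ell$. Hence
\[\zeta=\sum_{a\ne b\in\mathbf F_\ell}\kappa_{1,a}\cup\kappa_{2,b}=(A_1\kappa_1-\kappa_{1,\infty})\cup(A_2\kappa_2-\kappa_{2,\infty})-(T\xi-\kappa_{1,\infty}\cup\kappa_{2,\infty}).\]
The right-hand side is attached to the edge from the base vertex to its neighbour $\infty$. Summing over the $\ell+1$ edges at the base vertex gives $(\ell-1)(A_1A_2-T)\xi$. Summing over the edges at the other end gives $(A_1A_2T-A_1^2-A_2^2+2(\ell+1)-T^2)\xi$.
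\end{proof}

As $\mathrm{Frob}_\ell$ tends to a good element, the action of $Q_\infty$ on $H_f$ tends to
\begin{equation}\label{eq:euler}
-\alpha^{-2}\prod(1-\alpha\beta^{\pm1}\gamma^{\pm1})\ne0 .
\end{equation}

\subsection{Passage to the limit}

Fix a non-principal ultrafilter on the positive integers; limits in $n$ are taken along it. Let $\Gamma=\prod_nG_{S\cup Q_n}$, where $Q_n$ is a set of one or two auxiliary primes. A cochain on $\Gamma$, with values in a finite-dimensional $L$-vector space, is \emph{admissible} if it is the limit of a uniformly bounded sequence of continuous cochains on the factors. Continuous cochains on $G_S$ are examples.

An identity between admissible cochains holds modulo any given power of $p$ for most $n$, since otherwise a sequence of counterexamples would contradict it. Consequently an admissible $2$-cocycle with values in $L(1)$ has local invariants, at $S$ and at the sequences of auxiliary primes, and they sum to zero. For $v\in S$, an admissible $1$-cocycle restricts to a continuous cocycle on $G_{\Q_v}$, because that group is topologically finitely generated.

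Let $\sigma$ be good. Let $Z$ be the involution of $H_f$ which is $+1$ on the $\alpha$-eigenspace of $\sigma$ and $-1$ on the other eigenspace. Choose primes $\ell_n\to\infty$ with $\mathrm{Frob}_{\ell_n}\to\sigma$, such that $\ell_n$ splits in $\Q(\mu_{Mp^n},p^{1/p^n})$. Let $\tau=(\tau_n)$ be generators of tame inertia, normalised by a fixed basis of $\Z_p(1)$.

\begin{proposition}\label{prop:lift}
There are an admissible extension $0\to H_f\to\widetilde H\to H_f\to0$, with cocycle $\mathbf t$, and an admissible cocycle $\tilde\xi$ valued in $U\otimes\widetilde H$ which lifts $\xi_f$, such that:
\begin{enumerate}
\item $\mathbf t(\tau)=Z$;
\item $\widetilde H$ is de Rham at $p$;
\item $\exp^*\tilde\xi\in\eta\otimes\Fil^0\D(\widetilde H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Let $J_n$ be the integral version of $H_{K_1}$, for $\ell=\ell_n$. Put
\[\epsilon=d-1,\qquad J_n^1=J_n/(p^n,\epsilon^2),\qquad J_n^0=J_n/(p^n,\epsilon).\]
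Since the curves are affine, $J^0_n$ is the cohomology of level $K_0$ modulo $p^n$. There is an exact sequence
\[H^0\to J_n^0\xrightarrow{\ \epsilon\ }J_n^1\to J_n^0\to0,\]
in which $H^0$ is the degree zero cohomology modulo $p^n$. Fix an integral Hecke operator $e_f$, independent of $n$, which kills these $H^0$ and acts on $H_K$ as a non-zero multiple of the projector onto $H_f$.

Let $X$ be the Hecke operator $U'_\ell$ of \cite[\S2.4]{KLZ}, and let $\Tr=(\Tr_0,\Tr_\infty)$. The usual relations between degeneracy maps give the following facts modulo $p^n$. The kernel of $\Tr$ on $J_n^0$ is killed by $X^2-1$, and its cokernel by $T^2-4$. Moreover $\Tr$ intertwines $X$ with a companion matrix of $X^2-TX+1$.

Let $\alpha_n^{\pm1}$ be the roots of this polynomial on $H_f$, with $\alpha_n\to\alpha$. The operator $e=e_f(X^2-1)(X-\alpha_n^{-1})$ then satisfies $e^2=c_ne$ on $J^0_n$, for a scalar $c_n$ of bounded valuation.

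Now take ultraproducts and invert $p$, obtaining modules $\mathbf J^0,\mathbf J^1$ over the corresponding ring $\mathbf R$ formed from the rings $\cO/p^n$. The operator $e_0=e/c_n$ is idempotent on $\mathbf J^0$, and $\Tr_0$ identifies its image with $\mathbf R\otimes H_f$. The operator $e_1=3e_0^2-2e_0^3$ is idempotent on $\mathbf J^1$. Its image is an extension of $\mathbf R\otimes H_f$ by itself, so it is free of finite rank. Let $\widetilde H$ be its base change along the limit map $\mathbf R\to L$.

The inclusion of $e_1\mathbf J^1$ in $\mathbf J^1$, and the projection onto it, are given at each finite level by maps with bounded denominators. So $\widetilde H$ is admissible, and the classes $e_1\zeta_{\ell_n}$ define an admissible cocycle. The vector $(0,1)$ has a non-zero component in each eigenspace of the companion matrix. By Proposition \ref{prop:norm} and \eqref{eq:euler}, our cocycle therefore lifts a non-zero multiple of the class $\xi_f$. Rescaling it and adding a coboundary gives $\tilde\xi$.

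\emph{Proof of (1).} Let $\varphi$ be a sequence of Frobenius lifts. By Carayol's local-global compatibility, the characteristic polynomials of the Weil group at $\ell$ on $J_n[1/p]$ are given by the action of the torus on Jacquet modules. After a suitable choice of the generator $d$, this gives on $\widetilde H$ the relations
\[(\varphi-X)(\varphi-X^{-1})=0,\qquad(\varphi\tau-Xd)(\varphi\tau-X^{-1}d^{-1})=0.\]
The operators $\varphi$ and $\tau$ commute on $\widetilde H$, since $\tau$ is unipotent and $\ell_n\to1$ in $\Z_p$. As $X\equiv\alpha\bmod\epsilon$ and $\alpha^2\ne1$, it follows that $\tau$ acts as $1\pm\epsilon$ on $\ker(\varphi-X^{\pm1})$.

\emph{Proof of (2).} The image $\Lambda$ of $\prod J_n$ in $\widetilde H$ is a lattice. For each $r$, the $G_{\Q_p}$-module $\Lambda/p^r$ is a quotient of $J_n/\mathrm{torsion}$ for most $n$, since the torsion has bounded exponent. The level at $p$ is fixed. So all the $J_n[1/p]$ become semistable over one finite extension of $\Q_p$, with weights in $[0,k-1]$. By Liu's theorem \cite{Liu}, a lattice whose reductions all arise in this way is itself semistable over that extension.

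\emph{Proof of (3).} Fix $i>0$ and $\gamma\in\GL_2(\A_f^p)$. Since $p$ is a $p^n$-th power modulo $\ell_n$, one fixed cusp disc, over one fixed field $F$, lifts to level $K_1$ for all large $n$. So the maps $\alpha_i\circ\gamma:J_n\to\B_{k-1}$ are $G_F$-equivariant and uniformly bounded. The same is true of
\[\alpha^0=\sum_{0\le j<p^n}\alpha_i\gamma d^j,\qquad\alpha^1=\sum_{0\le j<p^n}j\,\alpha_i\gamma d^j.\]
Modulo $p^n$ these factor through $J_n^1$, and $\alpha^1\epsilon\equiv-\alpha^0$.

For finite-dimensional $W$, the Banach complex of continuous cochains of $G_F$ in $W\otimes\B_{k-1}$ has finite-dimensional cohomology, by Tate and Sen. Its differentials therefore have closed image. The maps $\alpha^0,\alpha^1$ induce bounded sequences in $\widetilde H^*\otimes\B_{k-1}$ whose coboundaries tend to zero. By the open mapping theorem they converge to equivariant maps $\tilde\alpha^0,\tilde\alpha^1$.

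Theorem \ref{thm:erl} applies to $\kappa_{1,0}\cup\kappa_{2,1}$. So by \eqref{eq:alphaexp}, the cocycles $\alpha^j(e_1\zeta_{\ell_n})$ have classes in the line through $\eta\cup\log\chi$. This is a closed condition, so it holds for $\tilde\alpha^j(\tilde\xi)$ as well. By (2), the identity \eqref{eq:alphaexp} also holds for $\widetilde H$. Hence $\tilde\alpha^j(\exp^*\tilde\xi)$ is a multiple of $\eta$.

It remains to see that the $\tilde\alpha^j$, for varying $i$ and $\gamma$, are jointly injective on $\Fil^0\D(\widetilde H)$. The map $\tilde\alpha^0$ factors through $H_f$. On $\Fil^0\D(H_f)$ it is a limit of $i$-th coefficients of $\ell_n$-stabilisations, so it is a non-zero multiple of $\alpha_i\gamma$. These maps are jointly injective on $\Fil^0\D(H_f)$, and the relation $\tilde\alpha^1\epsilon=-\tilde\alpha^0$ finishes the proof.
\end{proof}

\section{Arithmetic applications: vanishing of Selmer groups}

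\subsection{The height argument}

We need the vanishing of the adjoint Selmer group:
\begin{equation}\label{eq:ad}
\Hf(\Q,\End M(f))=0 .
\end{equation}
For $f$ without CM this is due to Newton and Thorne \cite[Theorem B]{NT}, for every $p$. For $f$ with CM, $\End M(f)$ is the sum of two finite order characters and a non-central critical twist of a newform of weight $2k-1$. Then \eqref{eq:ad} follows from class field theory and \cite[Theorem 14.2]{Ka}.

\begin{theorem}\label{thm:main}
Let $U'$ be a quotient of $U$ in which the period $\eta$ remains non-zero, and suppose that $V'=U'\otimes M(f)^*$ is absolutely irreducible. Then $\Hf(\Q,V'^*(1))=0$.
\end{theorem}

\begin{proof}
We project all classes to $U'$ and drop the primes from the notation. Suppose $0\ne y\in\Hf(\Q,V^*(1))$. By Proposition \ref{prop:nonzero}, there is a projection $H_f\to M(f)^*$ under which the image $\kappa\in H^1(\Q,V)$ of $\xi_f$ has $\exp^*\kappa\ne0$. Using this projection, we regard $y$ as a cocycle valued in $(U\otimes H_f)^*(1)$.

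\emph{Step 1: local conditions.} The representation $V^*(1)$ is pure of negative weight at every finite place. Hence $y$ is locally trivial away from $p$, and the kernel of $\exp^*$ on $H^1(\Q_p,V)$ is $\Hf(\Q_p,V)$. The space
\[\mathcal L=\{x\in H^1(\Q_p,V):\exp^*x\in\eta\otimes\Fil^0\D(M(f)^*)\}\]
is therefore spanned by $\Hf(\Q_p,V)$ and $\kappa$. Global reciprocity gives $\langle\kappa,y\rangle_p=0$, so $y$ annihilates $\mathcal L$.

\emph{Step 2: a Heisenberg cochain.} Put $\mathcal E=\End H_f$. Contracting over $U$ gives a class $\xi_f\cup y\in H^2(G_S,\mathcal E(1))$. Its local pairing with $a\in H^0(\Q_v,\mathcal E)$ is $\langle a\xi_f,y\rangle_v$, which vanishes by Step 1. By \eqref{eq:ad} and Poitou--Tate duality, a locally trivial class in this group is zero. Choose a continuous cochain $w$ on $G_S$ with $dw=\xi_f\cup y$.

\emph{Step 3: two deformations.} Let $\sigma$ be good, let $\sigma_1,\sigma_2\in G_\Omega$, and put $\sigma'=\sigma[\sigma_1,\sigma_2]$. Then $\sigma'$ is good, with the same involution $Z$. Every $1$-cocycle on $G_S$, valued in a representation of $\mathrm{Gal}(\Omega/\Q)$, takes the same value at $\sigma$ and $\sigma'$.

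Apply Proposition \ref{prop:lift} to $\sigma$ and $\sigma'$, using primes $\ell_n\ne\ell'_n$, and take the Baer difference of the results. This gives an admissible cocycle $\mathbf t$ valued in $\mathcal E$, and an admissible cochain $\xi'$, with
\[d\xi'=-\mathbf t\cup\xi_f,\qquad\mathbf t(\tau)=Z,\qquad\mathbf t(\tau')=-Z.\]
Properties (2) and (3) of the proposition pass to the Baer difference.

We claim that $\mathbf t$ is locally trivial at $S$. For $x\in H^1(G_S,\mathcal E(1))$, the invariants of $\mathbf t\cup x$ at the two auxiliary sequences are, up to a common sign, $\tr(Zx(\sigma))$ and $-\tr(Zx(\sigma'))$. These cancel. By Poitou--Tate duality, the restriction of $\mathbf t$ to $S$ comes from a class in $H^1(G_S,\mathcal E)$. That class is de Rham at $p$. Since $\mathcal E$ is pure of weight zero, the class lies in $\Hf(\Q,\mathcal E)$, which is zero by \eqref{eq:ad}.

\emph{Step 4: reciprocity.} The cochain
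\[\Theta=\xi'\cup y-\tr(\mathbf t\cup w)\]
is an admissible $2$-cocycle with values in $L(1)$. At $v\in S$, write $\mathbf t=da$. Then $\Theta$ is cohomologous to $(\xi'+a\xi_f)\cup y$, and $\xi'+a\xi_f$ is a cocycle. For $v=p$, its image in $H^1(\Q_p,V)$ lies in $\mathcal L$ by property (3). So by Step 1 the invariants of $\Theta$ at $S$ vanish.

At the sequence $(\ell_n)$, the module $U\otimes H_f$ has no cohomology, because $\sigma-1$ is invertible on it. There we have $\xi_f=db$, with $b=(\sigma-1)^{-1}\xi_f(\sigma)$, and the cocycle $\xi'-\mathbf t\cup b$ is a coboundary. Thus $\Theta$ is cohomologous to $-\tr(\mathbf t\cup(w-b\cup y))$, and $w-b\cup y$ is an unramified cocycle. Up to a fixed sign, the invariant is
\[\tr\bigl(Z\cdot(w(\sigma)-b\otimes y(\sigma))\bigr).\]
At $(\ell_n')$ we get the same expression with $-Z$ and $\sigma'$. The invariants sum to zero, so $\tr(Zw(\sigma))=\tr(Zw(\sigma'))$.

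\emph{Step 5: the commutator.} The equation $dw=\xi_f\cup y$ gives $w(\sigma')=w(\sigma)+\sigma w([\sigma_1,\sigma_2])$ and
\[w([\sigma_1,\sigma_2])=\pm\bigl(\xi_f(\sigma_1)\otimes y(\sigma_2)-\xi_f(\sigma_2)\otimes y(\sigma_1)\bigr).\]
Since $Z$ commutes with $\sigma$, Step 4 shows that
\begin{equation}\label{eq:sym}
\langle Z\kappa(\sigma_1),y(\sigma_2)\rangle=\langle Z\kappa(\sigma_2),y(\sigma_1)\rangle\qquad\text{for all }\sigma_1,\sigma_2\in G_\Omega .
\end{equation}

The span of $(\kappa,y)(G_\Omega)$ is a subrepresentation of $V\oplus V^*(1)$. By \eqref{eq:res} and irreducibility, it surjects onto both factors. If it were the graph of an isomorphism, then by \eqref{eq:res} that isomorphism would carry $y$ to $\kappa$. This is impossible, since $\kappa$ is not finite at $p$. So the span is all of $V\oplus V^*(1)$. By bilinearity, \eqref{eq:sym} now gives $\langle Zv,v^*\rangle=0$ for all $v\in V$ and $v^*\in V^*(1)$. This contradicts the invertibility of $Z$.
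\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (a) is Theorem \ref{thm:main} with $U'=U$.

In part (b), the two Selmer groups have the same dimension, by the Poitou--Tate formula for a critical representation. By the functional equation, we may replace $(f,g,s)$ by $(f^*,g^*,k+l-1-s)$. So we may assume $2s+2-k-l\ge1$. If $M(f\otimes g)$ is absolutely irreducible, Theorem \ref{thm:main} applies.

Otherwise, since $k>l$, both forms are induced from the same imaginary quadratic field. Then $M(f\otimes g)(s)$ is the sum of critical twists of two CM newforms, of weights $k+l-1$ and $k-l+1$. Both $L$-values are non-zero, and the result is \cite[Theorem 14.2]{Ka}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Both $E$ and $\rho$ are modular. Apply Theorem \ref{thm:A}(b) with $(k,l,s)=(2,1,1)$, and pass to $\mathrm{Sel}_{p^\infty}(E/F)$ by inflation--restriction as in \cite[\S11.7]{KLZ}.
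\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Take $h=g^*$. Conditions (ii) and (iii) hold, and (i) was not used before Theorem \ref{thm:main}. Here $U$ is a twist of $M(g)^*\otimes M(g)^*$, and we let $U'$ be its symmetric quotient. The non-zero pure tensor $\eta$ has non-zero image in $\D(U')$. Since $g$ is not of CM type and $k\ne l$, the representation $U'\otimes M(f)^*$ is absolutely irreducible. So Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
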